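\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\cA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\newtheorem{defs}{Definition}[section]
\newtheorem{them}[defs]{THEOREM}
\newtheorem{lemma}[defs]{Lemma}
\newtheorem{corollary}[defs]{Corollary}
\newtheorem{assumption}[defs]{Assumption}
\newtheorem{props}[defs]{Proposition}

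\title{Nonlinear stability of solitary gravity-capillary water waves\\ with non-constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the existence and nonlinear stability of small solitary gravity-capillary waves on a shear flow of finite depth. The velocity profile $U$ is any smooth function with $U''<0$, and the waves travel faster than the current. They minimise a conserved energy $\EE$ at a fixed small value of a conserved momentum $\II$, where both functionals contain Casimir terms. The surface, the velocity and the vorticity may all be perturbed. For strong surface tension the minimiser is unique up to translation and is orbitally stable with a Lipschitz estimate. For weak surface tension the set of minimisers is stable whenever the associated nonlinear Schr\"odinger equation is focussing, and we verify this condition in two parameter ranges. Stability holds in the energy space for as long as the solution exists, and no bound on a stronger norm is assumed.
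\end{abstract}

\section{Introduction}

\subsection{The model}

A layer of perfect fluid of unit density occupies a planar domain $\Omega$ between the bed $\{y=0\}$ and a free surface $\Gamma$. The surface approaches $\{y=1\}$ as $x\to\pm\infty$. It is oriented from left to right and need not be a graph. The velocity $\bs u$ and the deviation $p$ from hydrostatic pressure satisfy
\begin{align}
&\partial_t\bs u+(\bs u\cdot\nabla)\bs u+\nabla p=0,\qquad \nabla\cdot\bs u=0 &&\text{in }\Omega,\label{euler}\\
&u_2=0&&\text{on }y=0,\\
&\Gamma\text{ moves with the fluid},\qquad p=g(y-1)+\beta\kappa&&\text{on }\Gamma.\label{dynamic}
\end{align}
Here $g>0$ is gravity, $\beta>0$ is the coefficient of surface tension and $\kappa$ is the curvature, positive at a crest. The vorticity $q=\partial_yu_1-\partial_xu_2$ is carried by the flow. Far from the wave the fluid moves with velocity $(U(y),0)$.

\begin{assumption}\label{concave}
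$U\in C^\infty[0,1]$ and $U''<0$ on $[0,1]$.
\end{assumption}

Poiseuille flow is an example, and the shear need not be weak. A solitary wave is a localised disturbance of this flow which translates with constant speed $c$. We consider $c>\max U$. By reflection the results also hold for $U''>0$ and $c<\min U$.

Since the fluid may rise above $y=1$, we continue $U$ smoothly to $\R$, with $U''<0$ everywhere and $U''=-\cosh y$ for large $|y|$. By making $U''$ very negative just outside $[0,1]$ we arrange that $\sup_\R U$ is smaller than the speed $c_0$ defined below. Set
\[
\bs v=\bs u-(U(y),0),\qquad Y=(U')^{-1}(q),\qquad h_c=c-U,
\]
\[
\Psi_c(y)=\int_0^yh_c\,dt,\qquad R_c(y)=-\int_1^y(\Psi_c(t)-\Psi_c(1))U'(t)\,dt,
\]
and define
\begin{equation}\label{defF}
\begin{aligned}
\FF_c=\KK&+\int_\Omega\Big\{\frac12|\bs v|^2+\int_y^Y(\Psi_c(t)-\Psi_c(y))|U''(t)|\,dt\Big\}\,dx\,dy\\
&+\int_\Gamma R_c(y)\,dx-\int_\Gamma(\Psi_c(y)-\Psi_c(1))\,\bs v\cdot d\bs x,
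\end{aligned}
\end{equation}
where
\[
\KK=\frac g2\int_\Gamma(y-1)^2\,dx+\beta\int_\Gamma(|d\bs x|-dx).
\]
The functional $\FF_c$ is affine in $c$, and we define $\EE$ and $\II$ by
\[
\FF_c=\EE-c\,\II .
\]
They are the energy and the horizontal momentum, corrected by mass, circulation and Casimir terms so that all integrands are quadratic in the disturbance. Both are conserved (Appendix \ref{app conservation}).

\subsection{Heuristics}\label{heuristics}

For $c>\max U$ let
\[
n_c(k)=\min\Big\{\int_0^1h_c^2(\zeta'^2+k^2\zeta^2)\,dy\colon\zeta(0)=0,\ \zeta(1)=1\Big\},\qquad
\ell_c(k)=g+\beta k^2-n_c(k).
\]
The minimiser $\zeta$ solves Rayleigh's equation for the vertical displacement, and $\ell_c(k)=0$ is the dispersion relation. The function $n_c(k)$ is smooth, is $O(1+|k|)$ and satisfies $\partial_cn_c>0$. Differentiation with respect to $t=k^2$ gives
\[
\partial_tn_c=\int_0^1h_c^2\zeta^2\,dy,\qquad
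\partial_t^2n_c=-2\int_0^1h_c^2(\zeta_t'^2+t\zeta_t^2)\,dy<0,
\]
so $\ell_c$ is strictly convex in $k^2$. Since $n_c(0)=(\int_0^1h_c^{-2}\,dy)^{-1}$, there is a unique $c_{\mathrm B}>\max U$ with $n_{c_{\mathrm B}}(0)=g$. This is the long-wave speed of Burns \cite{Burns}. The critical surface tension is
\[
\beta_0=\partial_tn_{c_{\mathrm B}}\big|_{t=0}=g^2\int_0^1h_{c_{\mathrm B}}^2\Big(\int_0^yh_{c_{\mathrm B}}^{-2}\Big)^2dy,
\]
which equals $g/3$ for a uniform current.

In the \emph{strong case} $\beta>\beta_0$ we put $c_0=c_{\mathrm B}$ and $k_0=0$. In the \emph{weak case} $\beta<\beta_0$ the function $\ell_{c_{\mathrm B}}$ changes sign, and we make a further assumption.

\begin{assumption}\label{focussing}
In the weak case there exists $c_0\in(\max U,c_{\mathrm B})$ with $\min_k\ell_{c_0}(k)=0$, and the coefficient $\gamma$ in \eqref{gamma weak} is negative.
\end{assumption}

We prove in Appendix \ref{app focussing} that this holds for every profile when $\beta$ is close to $\beta_0$, and for all sufficiently small $\beta$ when $U'(1)\ge0$. By convexity the minimum is attained at a single $k_0>0$ and is non-degenerate. In both cases $\ell:=\ell_{c_0}$ therefore satisfies
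\begin{equation}\label{ell}
C^{-1}(|k|-k_0)^2\le\ell(k)\le C(|k|-k_0)^2,\qquad k\in\R .
\end{equation}

We expect solitary waves with momentum $\mu$, speed $c_0-\lambda\eps^2$ and elevation close to
\begin{equation}\label{ansatz}
w_A(x)=\begin{cases}\eps^2A(\eps x),&\mu=\eps^3\quad\text{(strong case)},\\
\sqrt2\,\eps\re\big(A(\eps x)e^{ik_0x}\big),&\mu=\eps\quad\ \text{(weak case)}.\end{cases}
\end{equation}
The amplitude $A$ is real in the strong case and complex in the weak case. It should be a ground state of the Korteweg--de Vries or the nonlinear Schr\"odinger equation. The respective energies are
\[
E_0(A)=\int_\R\Big\{\frac b2A'^2+\gamma A^3\Big\}\,dX\quad\text{and}\quad
E_0(A)=\int_\R\Big\{\frac b2|A'|^2+\gamma|A|^4\Big\}\,dX,
\]
and the momentum is $I_0(A)=\frac\alpha2\int_\R|A|^2\,dX$. Here $b=\frac12\ell''(k_0)>0$ and $\alpha=\partial_cn_{c_0}(k_0)>0$, and in the strong case
\begin{equation}\label{gamma strong}
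\gamma=\frac{g^3}2\int_0^1h_{c_{\mathrm B}}^{-4}\,dy>0 .
\end{equation}
We use the following classical facts; see Albert \cite{Albert}, Cazenave \& Lions \cite{CL} and Weinstein \cite{Weinstein}.

\begin{lemma}\label{model}
Let $\tau=\frac53$ in the strong case and $\tau=3$ in the weak case. There exists $\lambda_0>0$ such that
\[
\inf\{E_0(A)\colon A\in H^1(\R),\ I_0(A)=\nu\}=-\lambda_0\nu^\tau/\tau,\qquad\nu\ge0 .
\]
For $\nu=1$ the set $D_0$ of minimisers consists of the translates of
\[
A_0=-\frac{\alpha\lambda_0}{2\gamma}\sech^2\Big(\frac12\sqrt{\frac{\alpha\lambda_0}b}\,X\Big)\quad\text{or}\quad
A_0=\sqrt{\frac{\alpha\lambda_0}{2|\gamma|}}\,\sech\Big(\sqrt{\frac{\alpha\lambda_0}b}\,X\Big)
\]
respectively, multiplied in the weak case by an arbitrary factor $e^{i\omega}$. The minimisers satisfy $E_0'+\lambda_0I_0'=0$, and the $H^1$-distance from any minimising sequence to $D_0$ tends to zero. In the strong case $E_0''(A_0)+\lambda_0I_0''$ is $H^1$-coercive on the $L^2$-orthogonal complement of $\{A_0,A_0'\}$.
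\end{lemma}

\subsection{Main results}

We show that for each small $\mu>0$ the energy $\EE$ has minimisers with $\II=\mu$ and that they are smooth solitary waves (Theorem \ref{existence}). They form a stable set, and in the strong case each individual wave is orbitally stable (Theorem \ref{stability}). After rescaling they converge to the ground states above (Theorem \ref{convergence}).

We follow the two-step scheme which Breit \& Wahl\'en \cite{BW} apply to interfacial waves and which goes back to Buffoni \cite{Buffoni}.
\begin{itemize}
\item[1.] Fix the surface and minimise over the flow. Because $U''<0$, the functional $\FF_c$ is convex in the velocity and the vorticity. Its minimum $\VV_c$ depends only on the surface, and $\EE\ge\VV_c+c\mu$ for all $c$ near $c_0$ whenever $\II=\mu$.
\item[2.] Minimise $\max_c(\VV_c+c\mu)$ over the surface, using the model equation as a guide. For irrotational flow this maximum has the form $\KK+\mathrm{const}\cdot\mu^2/\LL$ found in \cite{BW}.
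\end{itemize}
The spectral splitting in Section \ref{main}, with its quadratic correction, is also taken from \cite{BW}. The remaining analysis is different. We describe the surface by the square root of the derivative of a conformal map. The surface energy is then exactly quadratic, and $\VV_c$ is a smooth functional on the whole of $H^1(\R)$, where the surfaces may be rough and overhanging. We can therefore minimise over a ball in the energy space, which solutions cannot leave. No penalisation is needed, and a local convexity argument replaces the proof of strict sub-additivity.

Several ingredients are borrowed. The use of convex Casimirs is due to Arnold \cite{Arnold}, and \eqref{defF} is a free-surface version of the pseudo-energy and pseudo-momentum of McIntyre \& Shepherd \cite{MS}. Energy-Casimir functionals for water waves appear in Constantin, Sattinger \& Strauss \cite{CSS}. Conformal coordinates were used variationally by Babenko \cite{Babenko}, and for general vorticity by Wahl\'en \& Weber \cite{WW}. Taking the square root is the device in Carleman's proof of the isoperimetric inequality \cite{Carleman}.

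Small solitary gravity-capillary waves with general vorticity were constructed by Groves \& Wahl\'en \cite{GW07} by spatial dynamics; see also Sinambela \cite{Sinambela}. As far as we know, their stability has remained open. Stability has been proved for irrotational waves (Mielke \cite{Mielke}, Buffoni \cite{Buffoni}), for constant vorticity (Groves \& Wahl\'en \cite{GW15}, the closest earlier result) and for a point vortex (Varholm, Wahl\'en \& Walsh \cite{VWW}, Slease, Walsh \& Zhong \cite{SWZ}). In these theorems the perturbations create no vorticity, and the solution is assumed to stay bounded in a norm stronger than the energy. Du \& Zou \cite{DZ} describe conditional orbital tracking of waves with a small vortex core on logarithmic time scales. For periodic waves with distributed vorticity, Constantin \& Strauss \cite{CS} obtained formal and linear stability properties, and Hur \& Lin \cite{HL} found linear instability over certain profiles with an inflection point. Buffoni \& Burton \cite{BB} proved conditional stability of a set of periodic minimisers, but they require the surface to resist bending.

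We do not treat $\beta=\beta_0$, profiles with inflection points, or waves with $c<\min U$ on a concave profile. We also do not know whether $\gamma<0$ throughout the weak case. Like the results just cited, our stability theorem does not assert that solutions exist for all time.

\section{The functional-analytic setting}

We write $\|\cdot\|_n$ for the norm of $H^n(\R)$ and use the unitary Fourier transform. Fix a compact interval $\CC\subset(\sup_\R U,\infty)$ with $c_0$ in its interior. Throughout this section $c\in\CC$, and we often omit the index $c$.

\subsection{Definition of the phase space}

Let $\Sigma=\R\times(0,1)$, with complex coordinate $\xi+is$. For real-valued $w\in H^1(\R)$ let $\tilde w$ be the harmonic function in $\Sigma$ which equals $w$ on $s=1$ and vanishes on $s=0$. Then $f=\tilde w_s+i\tilde w_\xi$ is holomorphic and real on $s=0$, and
\begin{equation}\label{f}
\hat f(k,s)=\frac{ke^{-ks}}{\sinh k}\,\hat w(k).
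\end{equation}
We define a holomorphic map $Z=x+iy$, real on $s=0$, and the elevation $\eta$ by
\[
Z'=(1+\tfrac12f)^2,\qquad\eta(\xi)=y(\xi,1)-1 .
\]
The fluid domain is $Z(\Sigma)$. On $s=1$ we have $|Z'|-\re Z'=2(\im\frac12f)^2=\frac12w'^2$, so that
\begin{equation}\label{K}
\KK(w)=\int_\R\Big\{\frac g2\,\eta^2\re Z'(\xi+i)+\frac\beta2\,w'^2\Big\}\,d\xi .
\end{equation}

Every physical domain arises in this way if its surface is asymptotically flat, has sufficient Sobolev regularity and meets neither itself nor the bed. Indeed, its conformal map has $Z'$ bounded away from zero and $Z'-1$ in a Sobolev space \cite[Theorem 3]{HIT}, and we take $f=2(\sqrt{Z'}-1)$ and $w=\int_0^1\re f\,ds$. We admit all $w\in H^1(\R)$, whether or not $Z$ is injective.

\begin{lemma}\label{chart}
Let $d\pi=(1-s)^{-2}\,d\xi\,ds$.
\begin{itemize}
\item[(i)] The following are continuous polynomial functions of $w\in H^1(\R)$:
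\[
Z'-1\in L^2(\Sigma),\quad(1-s)(Z'-1)\in L^\infty(\Sigma),\quad y-s\in H^1(\Sigma)\cap L^\infty(\Sigma),\quad\eta\in L^2(\R)\cap L^\infty(\R).
\]
\item[(ii)] $H^1_0(\Sigma)$ is continuously embedded in $L^r(\pi)$ for $2\le r<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The multiplier in \eqref{f} is bounded by $C(1+|k|)e^{-|k|(1-s)}$. Hence
\[
\sup_s\|f(\cdot,s)\|_0^2+\int_0^1\|f(\cdot,s)\|_{1/2}^2\,ds+\sup_\Sigma\,(1-s)|f|^2\le C\|w\|_1^2 .
\]
Since $\|f\|_{L^4(\R)}^2\le C\|f\|_0\|f\|_{1/2}$, we also have $\|f\|_{L^4(\Sigma)}\le C\|w\|_1$. This proves the first two claims. Next, $|\nabla(y-s)|=|Z'-1|$ and $y-s=\tilde w+y_2$, where $y_2=\frac14\int_0^s\re f^2$. Because $\partial_\xi y_2=\frac14\im f^2$, the function $y_2(\cdot,s)$ is bounded in $W^{1,1}(\R)$ by $C\|w\|_1^2$, uniformly in $s$. The other two claims follow.

(ii) For $r=2$ this is Hardy's inequality. For $r>2$, tile $\Sigma$ by squares $T$ whose side equals their distance from $\{s=1\}$. The scaled Sobolev inequality gives
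\[
\Big(\int_T|\phi|^r\,d\pi\Big)^{2/r}\le C\int_T|\nabla\phi|^2\,d\xi\,ds+C\int_T\phi^2\,d\pi,
\]
and we sum over $T$.
\end{proof}

In particular $\KK$ is a continuous polynomial on $H^1(\R)$. Moreover $|Z'|\le C(1-s)^{-1}$, so $|Z'|\phi\in L^2(\Sigma)$ for $\phi\in H^1_0(\Sigma)$.

\begin{defs}
A \emph{state} is a pair $z=(w,\psi)\in H^1(\R)\times H^1(\Sigma)$ with $\psi|_{s=0}=0$ and $\Delta\psi\in|Z'|L^2(\Sigma)$. Its vorticity is $q=U'(y)+|Z'|^{-2}\Delta\psi$. For two states we write
\[
d(z,z_*)=\|w-w_*\|_1+\|\nabla(\psi-\psi_*)\|_{L^2(\Sigma)}+\big\||Z'|(q-q_*)\big\|_{L^2(\Sigma)},
\]
where $Z$ belongs to $z$, and $\dist(z,D)=\inf_{z_*\in D}d(z,z_*)$.
\end{defs}

Here $\psi$ is the stream function of $\bs v=(\psi_y,-\psi_x)$, pulled back to $\Sigma$. Thus $d$ measures surface energy, kinetic energy and enstrophy.

Define $G_c\colon\R\to\R$ by $G_c(\Psi_c(y))=\frac12h_c(y)^2$. Then
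\[
G_c'\circ\Psi_c=h_c'=-U',\qquad G_c''\circ\Psi_c=h_c''/h_c .
\]
By our choice of extension, $h_c$, $h_c''$ and $1+|\Psi_c|$ are all comparable to $\cosh y$. Hence $C^{-1}\le G_c''\le C$, and all derivatives of $G_c(P)$ in $(c,P)$ grow at most polynomially in $P$. With $G_c^*$ the Legendre transform, put
\[
H_c(q,P)=G_c^*(-q)+qP+G_c(P),\qquad Q_c(P,\chi)=G_c(P+\chi)-G_c(P)-G_c'(P)\chi .
\]
Then $H_c(q,P)$ is comparable to $|q+G_c'(P)|^2$. The inner integral in \eqref{defF} equals $H_c(q,\Psi_c(y))$, as one sees by differentiating in $Y$.

For a general state we evaluate \eqref{defF} in the coordinates $(\xi,s)$. We define its last term by Green's formula,
\begin{equation}\label{green}
-\int_\Gamma(\Psi_c(y)-\Psi_c(1))\,\bs v\cdot d\bs x:=\int_\Sigma(\nabla\chi\cdot\nabla\psi+\chi\Delta\psi),\qquad\chi=\Psi_c(s)+\phi-\Psi_c(y),
\end{equation}
where $\phi\in H^1_0(\Sigma)$ is arbitrary. By Lemma \ref{chart} all terms are finite. The right-hand side of \eqref{green} is independent of $\phi$, because $C_0^\infty(\Sigma)$ is dense in $H^1_0(\Sigma)$. So $\EE$ and $\II$ are defined on all states.

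\subsection{Variational functionals}

Write $j=|Z'|^2-1$ and $h=h_c(s)$. For $\phi\in H^1_0(\Sigma)$ let
\begin{equation}\label{T}
\TT_c(w,\phi)=\int_\Sigma\Big\{\frac12h^2|Z'-1|^2+\frac12|\nabla\phi|^2+jh'\phi+|Z'|^2Q_c(\Psi_c(s),\phi)\Big\},
\end{equation}
and set
\[
\LL_c(w)=\min_\phi\TT_c(w,\phi),\qquad\VV_c(w)=\KK(w)-\LL_c(w).
\]
In terms of $\Theta=\Psi_c(s)+\phi$, the integrand in \eqref{T} is
\begin{equation}\label{Tint}
\tfrac12|\nabla\Theta|^2+|Z'|^2G_c(\Theta)-h^2\re Z'-\partial_s(h\phi).
\end{equation}

\begin{props}\label{smooth}
The minimum is attained at a unique $\phi_{c,w}$. The maps $(c,w)\mapsto\phi_{c,w}$ and $(c,w)\mapsto\VV_c(w)$ are $C^\infty$ on $\CC\times H^1(\R)$. The function $\Theta_{c,w}=\Psi_c(s)+\phi_{c,w}$ satisfies
\begin{equation}\label{Theta}
\Delta\Theta=|Z'|^2G_c'(\Theta).
\end{equation}
\end{props}

\begin{proof}
By Lemma \ref{chart}(i), $(1-s)^2j$ is a continuous polynomial in $w$ with values in $L^2(\pi)\cap L^\infty$. The first three terms in \eqref{T} are therefore continuous polynomials. The last term has the form
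\[
\int_\Sigma(1-s)^2|Z'|^2\,\phi^2\,\tilde Q(c,s,\phi)\,d\pi,
\]
where $\tilde Q$ and its derivatives in $(c,\phi)$ grow at most polynomially in $\phi$. Each formal derivative of this integral contains at least two factors from $H^1_0(\Sigma)$. Lemma \ref{chart}(ii) and H\"older's inequality bound these derivatives on bounded sets, so $\TT$ is smooth by Taylor's theorem. Finally $\partial_\phi^2\TT[\dot\phi,\dot\phi]\ge\|\nabla\dot\phi\|^2_{L^2}$. This gives a unique minimiser, and the implicit-function theorem gives its smoothness.
\end{proof}

Let $\psi_{c,w}=\Psi_c(y)-\Theta_{c,w}$. By \eqref{Theta}, $z_{c,w}=(w,\psi_{c,w})$ is a state with vorticity $q_{c,w}=-G_c'(\Theta_{c,w})$. The next identity carries out the first minimisation.

\begin{props}\label{reduction}
Every state $z=(w,\psi)$ satisfies $\FF_c(z)=\VV_c(w)+\RR_c(z)$, where
\[
\RR_c(z)=\int_\Sigma\Big\{\frac12|\nabla(\psi-\psi_{c,w})|^2+|Z'|^2H_c(q,\Theta_{c,w})\Big\}\ge0 .
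\]
Equality $\RR_c(z)=0$ holds exactly when $z=z_{c,w}$.
\end{props}

\begin{proof}
Write $P=\Psi_c(y)$ and $\chi=\Theta-P$. We have $\Delta\psi=|Z'|^2(q+G'(P))$ and
\[
H(q,P)+\chi(q+G'(P))=H(q,\Theta)-Q(P,\chi).
\]
Taking $\phi=\phi_{c,w}$ in \eqref{green} and completing the square, we find that
\[
\FF_c(z)=\RR_c(z)+\KK(w)+\int_\Gamma R(y)\,dx-\int_\Sigma\Big\{\frac12|\nabla\chi|^2+|Z'|^2Q(P,\chi)\Big\}.
\]
It remains to prove that, for all $w$ and $\phi$,
\begin{equation}\label{twoforms}
\int_\Sigma\Big\{\frac12|\nabla\chi|^2+|Z'|^2Q(P,\chi)\Big\}-\int_\Gamma R(y)\,dx=\TT_c(w,\phi).
\end{equation}
By Lemma \ref{chart}, $\nabla\chi$ and $|Z'|\chi$ depend continuously on $(w,\phi)$ in $L^2(\Sigma)$. Both sides of \eqref{twoforms} are therefore continuous, and we may take $w$ in the Schwartz class and $\phi\in C_0^\infty(\Sigma)$.

Let $N(y)=\int_0^yh_c^2$. Since $y$ is harmonic, we have $\Delta P=|Z'|^2G'(P)$ and $|\nabla P|^2=2|Z'|^2G(P)=\dv(N(y)\nabla y)$. Hence
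\[
\tfrac12|\nabla\chi|^2+|Z'|^2Q(P,\chi)=\tfrac12|\nabla\Theta|^2+|Z'|^2G(\Theta)-\dv\big(\chi\nabla P+N(y)\nabla y\big).
\]
The flux of the last vector field vanishes on $s=0$ and as $|\xi|\to\infty$. On $s=1$ it equals $(N(1)-R(y))\re Z'$. By the Cauchy--Riemann equations, $N(1)\re Z'(\xi+i)-\int_0^1h^2\re Z'\,ds$ is the $\xi$-derivative of a decaying function. Comparison with \eqref{Tint} now gives \eqref{twoforms}.
\end{proof}

\begin{corollary}\label{concavity}
We have $\partial_c\VV_c(w)=-\II(z_{c,w})$. If $w\ne0$, then $c\mapsto\VV_c(w)$ is strictly concave.
\end{corollary}

\begin{proof}
Proposition \ref{reduction} gives
\[
\VV_{c'}(w)=\VV_c(w)-(c'-c)\II(z_{c,w})-\RR_{c'}(z_{c,w}).
\]
The trace of $\psi_{c,w}-\psi_{c',w}$ on $s=1$ is $(c-c')\eta$. So $\RR_{c'}(z_{c,w})>0$ for $c'\ne c$ unless $\eta=0$, in which case $y=s$ and $w=0$.
\end{proof}

We now shrink $\CC$ and choose $M>0$ so that the finitely many derivatives of $\VV_c(w)$ and $\phi_{c,w}$ used below are bounded for $c\in\CC$ and $\|w\|_1\le M$.

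\begin{lemma}\label{distance}
Let $z_*=z_{c_*,w_*}$ with $c_*\in\CC$, and suppose that $\|w\|_1,\|w_*\|_1\le M$. Then $d=d(z,z_*)$ satisfies
\begin{equation}\label{dR}
d\le C\big(\RR_c(z)^{1/2}+\|w-w_*\|_1+|c-c_*|\big),\qquad\RR_c(z)^{1/2}\le C(d+|c-c_*|).
\end{equation}
If in addition $\VV_{c_*}'(w_*)=0$, $c_*\le c_0$ and $d$ is small, then
\begin{equation}\label{continuity}
|\FF_{c_*}(z)-\FF_{c_*}(z_*)|\le Cd^2,\qquad|\II(z)-\II(z_*)|\le Cd .
\end{equation}
\end{lemma}

\begin{proof}
The quantity $\RR_c(z)$ is comparable to $d(z,z_{c,w})^2$. By Lemma \ref{chart} and Proposition \ref{smooth}, $\psi_{c,w}\in H^1(\Sigma)$ is a Lipschitz function of $(c,w)$. Since $G_c'(\Psi_c(s))$ does not depend on $c$,
\[
|q_{c,w}-q_*|\le C|\phi_{c,w}-\phi_*|+C|c-c_*|\,|\phi_*|(1+|\phi_*|)^r
\]
for some $r$, where $\phi_*=\phi_{c_*,w_*}$. Multiplying by $|Z'|\le C(1-s)^{-1}$ and using Lemma \ref{chart}(ii), we obtain \eqref{dR}. The first estimate in \eqref{continuity} follows from \eqref{dR} and Proposition \ref{reduction}. For the second, take $c=c_*+d$ and note that
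\[
d\,\II(z)=\FF_{c_*}(z)-\FF_c(z)=\VV_{c_*}(w)-\VV_c(w)+O(d^2)=d\,\II(z_*)+O(d^2).\qedhere
\]
\end{proof}

\subsection{Taylor coefficients and higher regularity}

Let $\VV_{c,n}$ be the term of degree $n$ in the Taylor expansion of $\VV_c$ at $w=0$. We use the same notation for the associated symmetric $n$-linear form. The terms of degree zero and one vanish.

\begin{lemma}\label{taylor}
\
\begin{itemize}
\item[(i)] $\VV_{c,2}(w)=\frac12\int_\R\ell_c(k)|\hat w|^2\,dk$.
\item[(ii)] For $n\ge3$ and functions with compact spectrum,
\[
\VV_{c,n}(w_1,\dots,w_n)=(2\pi)^{1-n/2}\int_{k_1+\dots+k_n=0}\sigma_n(k_1,\dots,k_n)\prod_i\hat w_i(k_i)\,dk_1\cdots dk_{n-1}.
\]
The symbol $\sigma_n$ is real, even, symmetric, independent of $\beta$, and jointly continuous in $c$ and $k_1,\dots,k_n$.
\item[(iii)] For $c=c_{\mathrm B}$ the value $\sigma_3(0,0,0)$ is the number \eqref{gamma strong}.
\end{itemize}
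\end{lemma}

\begin{proof}
(i) The quadratic part of $\KK$ is $\frac12\int(gw^2+\beta w'^2)$. That of $\TT_c$ is
\[
\int_\Sigma\Big\{\frac12h^2|\nabla\tilde w|^2+\frac12|\nabla\phi|^2+2h'\tilde w_s\phi+\frac{h''}{2h}\phi^2\Big\}=\frac12\int_\Sigma h^2|\nabla(\tilde w-\phi/h)|^2,
\]
where we have integrated by parts and used $\dv(h^2\nabla\tilde w)=2hh'\tilde w_s$. Its minimum over $\phi$ is $\frac12\int n_c|\hat w|^2$.

(ii) Expand \eqref{Theta}. The term $\phi_n$ of degree $n$ in $\phi_{c,w}$ solves a Dirichlet problem for $-\Delta+h''/h$. The right-hand side is a polynomial in $f,\bar f,\phi_1,\dots,\phi_{n-1}$ whose coefficients are smooth functions of $(c,s)$. The Dirichlet inverse of $-\partial_s^2+k^2+h''/h$ is a continuous function of $(c,k)$ with values in the bounded operators $C[0,1]\to C^2[0,1]$. Starting from \eqref{f}, we find by induction that $\phi_n$ has a continuous real symbol with values in $C^2[0,1]$. Now substitute into \eqref{K} and \eqref{T}, using $\eta=\int_0^1\re(Z'-1)\,ds$. The symbols are even because the forms are real.

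(iii) At $k_1=\dots=k_n=0$ this recursion is the one for constant $w$. For such $w$ the depth is $\delta=Z'=(1+\frac12w)^2$. By \eqref{Tint}, the value of $\VV_c$ per unit length in $\xi$ is $\delta V(\delta)$, where
\[
V(\delta)=\frac g2(\delta-1)^2+\int_0^1h^2\,ds-\min\int_0^\delta\Big\{\frac12\Theta_y^2+G(\Theta)\Big\}\,dy
\]
and the minimum is taken with $\Theta(0)=0$, $\Theta(\delta)=\Psi_c(1)$. Along the minimiser $r=\frac12\Theta_y^2-G(\Theta)$ is constant, and $V'(\delta)=g(\delta-1)+r$. Moreover
\[
\delta=\int_0^1\frac{h\,ds}{\sqrt{h^2+2r}}=1-\frac rg+\frac32r^2\int_0^1h^{-4}\,ds+O(r^3).
\]
Hence $V'(\delta)=\frac32g^3(\delta-1)^2\int_0^1h^{-4}\,ds+O(|\delta-1|^3)$. Since $V(1)=0$, the claim follows.
\end{proof}

The coefficient in Assumption \ref{focussing} is
\begin{equation}\label{gamma weak}
\gamma=\frac32\sigma_4(k_0,k_0,-k_0,-k_0)-\frac{9\sigma_3(k_0,k_0,-2k_0)^2}{4\ell(2k_0)}-\frac{9\sigma_3(k_0,-k_0,0)^2}{2\ell(0)},
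\end{equation}
with the symbols taken at $c=c_0$. It is computed by solving linear ordinary differential equations on $[0,1]$, and it does not involve the extension of $U$.

\begin{props}\label{regularity}
Suppose that $\VV_c'(w)=0$ and that $\|w\|_1$ is sufficiently small. Then $z_{c,w}$ is a smooth solution of \eqref{euler}--\eqref{dynamic} which travels with speed $c$. Its surface is a graph, $u_1<c$ everywhere, and $q$ is constant on streamlines and takes values in $U'([0,1])$.
\end{props}

\begin{proof}
Choose $K$ so that $\ell_c(k)+K\ge C^{-1}(1+k^2)$. The smooth map $w\mapsto\VV_c'(w)+Kw$ from $H^1$ to $H^{-1}$ has a smooth inverse $\Lambda$ near zero, and $\Lambda$ commutes with translations. Thus $w(\cdot+t)=\Lambda(Kw(\cdot+t))$. If $w\in H^n$, then $t\mapsto w(\cdot+t)$ is of class $C^{n+1}$ in $H^{-1}$. It is then of class $C^{n+1}$ in $H^1$, so $w\in H^{n+2}$. Hence $w$ lies in every Sobolev space, and the chain rule gives $\|w\|_5\le C\|w\|_1$.

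By \eqref{f} and elliptic regularity for \eqref{Theta}, $Z'-1$ and $\phi_{c,w}$ lie in every Sobolev space and are small in $C^1(\overline\Sigma)$. So $Z$ maps $\Sigma$ diffeomorphically onto the region below a graph, and $\Theta_y>0$. In the moving frame, the velocity $(-\Theta_y,\Theta_x)$ and the pressure $p=G(\Theta)-\frac12(\Theta_x^2+\Theta_y^2)$ satisfy the steady Euler equations and the kinematic conditions.

To verify the dynamic condition, let $\varphi\in C_0^\infty(\R)$. Let $\Xi$ be a bounded holomorphic function which is real on $s=0$ and has $\im\Xi=\varphi$ on $s=1$. The variation $\dot Z=Z'\Xi$ is admissible, because $\dot f=(Z'\Xi)'/(1+\frac12f)$ is holomorphic, is real on $s=0$ and lies in every Sobolev space. Viewing $\Xi$ as a vector field, we find that the variation of $|Z'|^2$ is $\dv(|Z'|^2\Xi)$. By \eqref{Theta} and the Cauchy--Riemann equations, the variation of \eqref{Tint} at fixed $\phi$ is
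\[
\dv\Big(\big(|Z'|^2G(\Theta)+\tfrac12|\nabla\Theta|^2\big)\Xi-(\Xi\cdot\nabla\Theta)\nabla\Theta\Big)-\partial_\xi(h^2\re\dot Z).
\]
The horizontal fluxes cancel as $|\xi|\to\infty$, the flux through $s=0$ vanishes, and the flux through $s=1$ is $p|Z'|^2\varphi$. The normal displacement of the surface is $|Z'|\varphi$, so the variation of $\KK$ is $\int(g\eta+\beta\kappa)|Z'|^2\varphi\,d\xi$. Therefore
\[
0=\VV_c'(w)[\dot w]=\int_\R(g\eta+\beta\kappa-p)|Z'|^2\varphi\,d\xi
\]
for all $\varphi$, which gives \eqref{dynamic}.
\end{proof}

\section{Existence and stability}\label{main}

In this section we suppose that Assumption \ref{concave} holds, and that either $\beta>\beta_0$, or $\beta<\beta_0$ and Assumption \ref{focussing} holds. We state the three main theorems first.

\begin{them}\label{existence}
There exist $M,\mu_0>0$ such that the following statements hold for $0<\mu<\mu_0$.
\begin{itemize}
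\item[(i)] The energy $\EE$ attains its infimum $e_\mu$ over
\[
S_\mu=\{z=(w,\psi)\colon\|w\|_1<M,\ \II(z)=\mu\}.
\]
The set $D_\mu$ of minimisers consists of non-trivial smooth solitary waves with the properties listed in Proposition \ref{regularity}.
\item[(ii)] If $\|w_n\|_1\le M$, $\II(z_n)\to\mu$ and $\limsup\EE(z_n)\le e_\mu$, then $\dist(z_n,D_\mu)\to0$.
\item[(iii)] If $\beta>\beta_0$, then $D_\mu$ consists of the translates of a single wave.
\end{itemize}
\end{them}

\begin{them}\label{stability}
Let $0<\mu<\mu_0$. Consider any family of states $z(t)$, $0\le t<T\le\infty$, along which $\EE$ and $\II$ are constant and for which $t\mapsto w(t)\in H^1(\R)$ is continuous.
\begin{itemize}
\item[(i)] For each $\delta_1>0$ there exists $\delta_2>0$, independent of the family and of $T$, such that
\[
\dist(z(0),D_\mu)<\delta_2\quad\Longrightarrow\quad\dist(z(t),D_\mu)<\delta_1\ \text{ for all }t\in[0,T).
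\]
\item[(ii)] If $\beta>\beta_0$, there exist $\delta_\mu,C_\mu>0$ such that $\dist(z(0),D_\mu)<\delta_\mu$ implies
\[
\sup_{0\le t<T}\dist(z(t),D_\mu)\le C_\mu\dist(z(0),D_\mu).
\]
\end{itemize}
\end{them}

By Appendix \ref{app conservation}, this theorem applies to classical solutions of \eqref{euler}--\eqref{dynamic} on their whole interval of existence. It allows the surface to overturn and the vorticity gradient to grow without bound.

\begin{them}\label{convergence}
Let $\eps$ and $\mu$ be related by \eqref{ansatz}. As $\mu\downarrow0$, the profile $w$ and the speed $c$ of a wave in $D_\mu$ satisfy
\[
\inf_{A\in D_0}\|w-w_A\|_1=o(\mu^{1/2}),\qquad c=c_0-\lambda_0\eps^2+o(\eps^2),
\]
uniformly over $D_\mu$.
\end{them}

The proofs occupy the remainder of the section. Note that $\eps^3\le\mu\le\eps$ in both cases. We abbreviate $\VV_n=\VV_{c_0,n}$.

We begin with a change of variables. Let $S=\{k\colon||k|-k_0|\le\delta_0\}$, where $\delta_0=1$ in the strong case and $\delta_0=k_0/4$ in the weak case. Split $w=w_1+w_2$, where $w_1$ has spectrum in $S$ and $w_2$ has spectrum outside $S$. Lemma \ref{taylor}(ii) and Young's inequality give
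\begin{equation}\label{multi}
|\VV_n(w_1,\dots,w_1,u)|\le C\|\hat w_1\|_{L^1}^{n-2}\|w_1\|_0\|u\|_0,\qquad u\in H^1(\R),\ n\ge3,
\end{equation}
because only a bounded part of the spectrum of $u$ contributes. Let $F=F(w_1)$ be the function with spectrum outside $S$ such that $\int Fu=3\VV_3(w_1,w_1,u)$ for all $u$ with spectrum outside $S$. By \eqref{ell}, the multiplier $m(k)=(b(|k|-k_0)^2/\ell(k))^{1/2}$ is continuous and positive on $S$, with $m(\pm k_0)=1$. We write
\begin{equation}\label{Phi}
w_1=m(D)w_A,\qquad w_2=\eps\mu^{1/2}B-\ell(D)^{-1}F(w_1).
\end{equation}

Let $X_\eps$ be the Hilbert space of pairs $\bs A=(A,B)$ of $H^1$-functions, where $A$ has spectrum in $[-\delta_0/\eps,\delta_0/\eps]$ and $B$ has spectrum outside $S$. Its norm is given by $\|\bs A\|^2=\|A\|_1^2+\|B\|^2$, with $\|B\|^2=\int\ell|\hat B|^2\,dk$. Formula \eqref{Phi} defines a polynomial bijection $\Phi_\eps\colon X_\eps\to H^1(\R)$ with polynomial inverse. Translations of $w$ act isometrically on $X_\eps$: they translate $A$ and $B$, and in the weak case they also rotate the phase of $A$. Set
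\begin{align*}
\cA_\eps(\bs A,\lambda)&=(\eps^2\mu)^{-1}\VV_{c_0-\lambda\eps^2}(\Phi_\eps\bs A)-\lambda,\\
\cA_0(\bs A,\lambda)&=E_0(A)+\tfrac12\|B\|^2+\lambda(I_0(A)-1).
\end{align*}
For $c=c_0-\lambda\eps^2$ and $w=\Phi_\eps\bs A$ we then have
\begin{equation}\label{scaling}
\VV_c(w)+c\mu=c_0\mu+\eps^2\mu\,\cA_\eps(\bs A,\lambda).
\end{equation}

\begin{lemma}\label{normal form}
As $\eps\to0$, the difference $\cA_\eps-\cA_0$ and its first two derivatives tend to zero, uniformly on bounded subsets of $X_\eps\times\R$.
\end{lemma}

\begin{proof}
On bounded sets, \eqref{multi} and \eqref{Phi} give
\[
\|w_1\|_1\le C\mu^{1/2},\quad\|\hat w_1\|_{L^1}\le C(\eps\mu)^{1/2},\quad\|F\|_0\le C\eps^{1/2}\mu,\quad\|w_2\|_1\le C\eps\mu^{1/2}.
\]
The derivatives of $\Phi_\eps$ are also $O(\mu^{1/2})$ in $H^1$. Expand $\VV_c(w_1+w_2)$ about $(c_0,0)$. Each of the following terms is $O(\eps^2\mu^{3/2})$, together with its first two derivatives in $(\bs A,\lambda)$.
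\begin{itemize}
\item[(a)] The remainder $\VV_{c_0}-\sum_{n\le6}\VV_n$, which is $O(\mu^{7/2})$.
\item[(b)] The terms of $\VV_3,\dots,\VV_6$ with at least two factors $w_2$, by boundedness on $H^1$.
\item[(c)] The terms of $\VV_4,\VV_5,\VV_6$ with one factor $w_2$, and $\VV_5(w_1)$ and $\VV_6(w_1)$, by \eqref{multi}.
\item[(d)] The difference $\VV_c(w)-\VV_{c_0}(w)-\frac12\lambda\eps^2\int\partial_cn_{c_0}|\hat w_1|^2$, which is $O(\eps^2\mu^{3/2}+\eps^4\mu)$.
\end{itemize}
After completing the square in $w_2$, we are left with
\[
\frac{\eps^2\mu}2\big(b\|A'\|_0^2+\|B\|^2\big)+\frac{\lambda\eps^2}2\int\partial_cn_{c_0}|\hat w_1|^2+\VV_3(w_1)+\Big[\VV_4(w_1)-\frac12\int\ell^{-1}|\hat F|^2\Big].
\]
In the strong case the bracket is $O(\eps\mu^2)=o(\eps^2\mu)$. In the weak case the choice of $\delta_0$ has three consequences. First, $\VV_3(w_1)=0$. Second, only products of two positive and two negative frequencies contribute to $\VV_4(w_1)$. Third, $\VV_3(w_1,w_1,\cdot)$ has spectrum within $k_0/2$ of $\{0,\pm2k_0\}$, where $\ell^{-1}$ is continuous.

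Substitute $k=\pm k_0+\eps K$ and divide by $\eps^2\mu$. Apart from the first term, each surviving term becomes a multilinear form in $A$ and $\bar A$. Its symbol is bounded uniformly in $\eps$ and converges locally uniformly to a constant. Since
\[
\|\hat A\|_{L^1(|K|>L)}+\|\hat A\|_{L^2(|K|>L)}\le CL^{-1/2}\|A\|_1,\qquad L\ge1,
\]
these forms converge in norm on $H^1$. The term containing $\lambda$ tends to $\lambda I_0(A)$. In the strong case the cubic term tends to $\gamma\int A^3$, by Lemma \ref{taylor}(iii). In the weak case $\VV_4(w_1)$ yields the first term in \eqref{gamma weak}, and
\[
F=\tfrac32\eps^2\big\{2\sigma_3(k_0,k_0,-2k_0)\re(A^2e^{2ik_0\xi})+2\sigma_3(k_0,-k_0,0)|A|^2\big\}+o(\eps^{3/2})\quad\text{in }L^2
\]
yields the other two.
\end{proof}

The next lemma confines states of low energy to a bounded set on which Lemma \ref{normal form} applies.

\begin{lemma}\label{apriori}
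If $M$ is small enough, there exists $\rho_0$ with the following property for all small $\mu$. Every state with $\|w\|_1\le M$, $\II(z)\le2\mu$ and $\EE(z)\le c_0\II(z)$ satisfies $\|w\|_1^2\le C\mu$ and $\|\Phi_\eps^{-1}w\|\le\rho_0$.
\end{lemma}

\begin{proof}
Let $c_1=\min\CC<c_0$. Then $\ell_{c_1}(k)\ge C^{-1}(1+k^2)$. For small $M$, Proposition \ref{reduction} therefore gives
\[
C^{-1}\|w\|_1^2\le\VV_{c_1}(w)\le\FF_{c_1}(z)\le2(c_0-c_1)\mu .
\]
In particular $\|A\|_0\le C$ and $\|\hat w_1\|_{L^1}\le C\mu^{1/2}$.

Define $\rho\ge0$ by $\int\ell|\hat w|^2=\eps^2\mu\rho^2$. Then $\|A'\|_0\le C\rho$ and $\|w_2\|_1\le C\eps\mu^{1/2}\rho$. Since $\|\hat A\|_{L^1}^2\le C\|A\|_0\|A'\|_0$, we also have $\|\hat w_1\|_{L^1}^2\le C\eps\mu\rho$. We estimate the terms in $\VV_{c_0}(w)-\VV_2(w)$, divided by $\eps^2\mu$.
\begin{itemize}
\item The term $\VV_3(w_1)$ vanishes in the weak case and is $O(\rho^{1/2})$ in the strong case.
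\item The term $\VV_3(w_1,w_1,w_2)$ is $O(\rho^{3/2})$.
\item Terms of degree $4$ to $6$ with at most one factor $w_2$ are $O(\rho)$.
\item Terms with at least two factors $w_2$ are $O(\mu^{1/2}\rho^2)$.
\item The Taylor remainder is $O(\mu^{1/2})$.
\end{itemize}
As $\VV_{c_0}(w)\le\FF_{c_0}(z)\le0$, it follows that $\rho^2\le C(1+\rho^{3/2}+\mu^{1/2}\rho^2)$. Hence $\rho\le C$, and \eqref{Phi} bounds $A$ and $B$.
\end{proof}

Enlarge $\rho_0$ so that the ball $\{\|\bs A\|\le\rho_0\}$ contains the unit neighbourhood of $D_0\times\{0\}$. Choose $\nu_1\ge1$ with $I_0\le\nu_1$ on this ball, and put $\lambda_1=2\lambda_0\nu_1^{\tau-1}$. The second minimisation concerns
\[
\JJ_\eps(\bs A)=\max_{\lambda_0/4\le\lambda\le\lambda_1}\cA_\eps(\bs A,\lambda),\qquad\bs A\in X_\eps,\quad\|\bs A\|\le\rho_0 .
\]

\begin{props}\label{minimisers}
For small $\eps$, every minimising sequence for $\JJ_\eps$ has a subsequence which converges in $X_\eps$ after translations. At each minimiser $\bs A_*$ the maximum is attained at a unique $\lambda_*$, and $(\bs A_*,\lambda_*)$ is a critical point of $\cA_\eps$. As $\eps\to0$,
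\[
\min\JJ_\eps\to-\lambda_0/\tau,\qquad\dist(\bs A_*,D_0\times\{0\})\to0,\qquad\lambda_*\to\lambda_0,
\]
uniformly over the minimisers.
\end{props}

\begin{proof}
\emph{Localisation.} Define $\JJ_0$ from $\cA_0$ in the same way, with no restriction on the spectrum of $A$. By Lemma \ref{model},
\[
\JJ_0(\bs A)\ge\tfrac12\|B\|^2+J(I_0(A)),\qquad J(\nu)=-\frac{\lambda_0}\tau\nu^\tau+\max\Big\{\frac{\lambda_0}4(\nu-1),\ \lambda_1(\nu-1)\Big\}.
\]
On $[0,1]$ the function $J$ is concave with $J(0)>J(1)$, because $\tau<4$. On $[1,\nu_1]$ it is strictly increasing. So $\inf\JJ_0=J(1)=-\lambda_0/\tau$, and along any minimising sequence $B\to0$, $I_0(A)\to1$ and $E_0(A)\to-\lambda_0/\tau$. By Lemma \ref{model}, such a sequence approaches $D_0\times\{0\}$.

Lemma \ref{normal form}, with a Fourier truncation of $A_0$ as test function, now shows that $\inf\JJ_\eps\to-\lambda_0/\tau$. It also shows that, for any $\theta>0$ and all sufficiently small $\eps$, every minimising sequence for $\JJ_\eps$ eventually lies within distance $\theta$ of $D_0\times\{0\}$. After translating and passing to a subsequence, we may assume that the sequence $\{\bs A_n\}$ converges weakly and lies in the ball of radius $2\theta$ about one point $(e^{i\omega}A_0,0)$. In the strong case $\omega=0$.

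\emph{Compactness.} On this ball, for $\lambda\in[\lambda_0/4,\lambda_1]$,
\[
\partial_{\bs A}^2\cA_0[\dot{\bs A},\dot{\bs A}]\ge b\|\dot A'\|_0^2+\tfrac14\alpha\lambda_0\|\dot A\|_0^2+\|\dot B\|^2-C\int(|A_0|+\theta)|\dot A|^2\,dX .
\]
Fix $\theta$ small. By Lemma \ref{normal form} there exists $\delta>0$ such that, for small $\eps$,
\[
\partial_{\bs A}^2\cA_\eps[\dot{\bs A},\dot{\bs A}]\ge\delta\|\dot{\bs A}\|^2-W(\dot A),\qquad W(\dot A)=C\int|A_0||\dot A|^2\,dX .
\]
The resulting midpoint inequality survives taking the maximum over $\lambda$. Thus
\[
\inf\JJ_\eps\le\JJ_\eps\Big(\frac{\bs A_n+\bs A_{n'}}2\Big)\le\frac{\JJ_\eps(\bs A_n)+\JJ_\eps(\bs A_{n'})}2-\frac\delta8\|\bs A_n-\bs A_{n'}\|^2+\frac18W(A_n-A_{n'}).
\]
The form $W$ is compact on $H^1(\R)$, so $W(A_n-A_{n'})\to0$. Hence $\{\bs A_n\}$ is a Cauchy sequence, and its limit is a minimiser.

\emph{Criticality.} Every minimiser $\bs A_*$ is non-zero and lies in the interior of the ball of radius $\rho_0$. By Corollary \ref{concavity} the maximiser $\lambda_*$ is unique. The maximiser $\lambda_t$ at $\bs A_*+t\dot{\bs A}$ therefore tends to $\lambda_*$ as $t\to0$, and
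\[
0\le\JJ_\eps(\bs A_*+t\dot{\bs A})-\JJ_\eps(\bs A_*)\le t\,\partial_{\bs A}\cA_\eps(\bs A_*,\lambda_t)[\dot{\bs A}]+O(t^2).
\]
It follows that $\partial_{\bs A}\cA_\eps(\bs A_*,\lambda_*)=0$. Testing with $(A_*,0)$ gives $E_0'(A_*)[A_*]+2\lambda_*I_0(A_*)\to0$ as $\eps\to0$. Since $A_*$ approaches $D_0$, we conclude that $\lambda_*\to\lambda_0$. So $\lambda_*$ is an interior maximiser, and $\partial_\lambda\cA_\eps(\bs A_*,\lambda_*)=0$.
\end{proof}

\begin{props}\label{growth}
Let $\beta>\beta_0$. There exist $\theta,\delta>0$ such that the following holds for small $\eps$ and each minimiser $\bs A_*$. If $\|\bs A-\bs A_*\|\le\theta$, then after a translation of $\bs A$ there exists $\lambda\in[\lambda_0/4,\lambda_1]$ with
\[
|\lambda-\lambda_*|\le C\|\bs A-\bs A_*\|,\qquad\cA_\eps(\bs A,\lambda)\ge\cA_\eps(\bs A_*,\lambda_*)+\delta\|\bs A-\bs A_*\|^2 .
\]
\end{props}

\begin{proof}
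We may assume that $\bs A_*$ is within $\theta$ of $(A_0,0)$. Write $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product. The function $t\mapsto\langle A(\cdot+t)-A_*,A_0'\rangle$ is $O(\theta)$ at $t=0$, and its derivative is close to $\|A_0'\|_0^2$ for small $t$. It therefore has a zero with $|t|\le C\theta$. After this translation, $\dot{\bs A}=\bs A-\bs A_*$ satisfies $\langle\dot A,A_0'\rangle=0$ and $\|\dot{\bs A}\|\le C\theta$.

Take $\lambda=\lambda_*+K\langle A_0,\dot A\rangle$. The Hessian of $\cA_0$ at $((A_0,0),\lambda_0)$ in the direction $(\dot{\bs A},\lambda-\lambda_*)$ is
\[
\big(E_0''(A_0)+\lambda_0I_0''\big)[\dot A,\dot A]+\|\dot B\|^2+2K\alpha\langle A_0,\dot A\rangle^2 .
\]
By Lemma \ref{model} this is at least $4\delta\|\dot{\bs A}\|^2$ for some $\delta>0$, once $K$ is fixed large enough. For small $\theta$ and $\eps$, Lemma \ref{normal form} gives the lower bound $2\delta\|\dot{\bs A}\|^2$ for the Hessian of $\cA_\eps$ along the segment from $(\bs A_*,\lambda_*)$ to $(\bs A,\lambda)$. Now apply Taylor's formula at the critical point.
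\end{proof}

\begin{proof}[Proof of Theorems \ref{existence} and \ref{convergence}]
Put $e_\mu=c_0\mu+\eps^2\mu\min\JJ_\eps$, so that $e_\mu<c_0\mu$. Given a minimiser $\bs A_*$ of $\JJ_\eps$, let
\[
w_*=\Phi_\eps\bs A_*,\qquad c_*=c_0-\lambda_*\eps^2,\qquad z_*=z_{c_*,w_*}.
\]
By Proposition \ref{minimisers} and \eqref{scaling}, we have $\VV_{c_*}'(w_*)=0$ and $\partial_c\VV_{c_*}(w_*)=-\mu$. Corollary \ref{concavity} and Proposition \ref{reduction} then give $\II(z_*)=\mu$ and $\EE(z_*)=e_\mu$. Since $\|w_*\|_1\le C\mu^{1/2}$, the state $z_*$ lies in $S_\mu$ and Proposition \ref{regularity} applies to it.

Let $\{z_n\}$ be a sequence as in part (ii). For large $n$, Lemma \ref{apriori} shows that $\bs A_n=\Phi_\eps^{-1}w_n$ satisfies $\|\bs A_n\|\le\rho_0$. We have $\VV_c(w_n)+c\II(z_n)\le\EE(z_n)$ for all $c\in\CC$. By \eqref{scaling}, $\{\bs A_n\}$ is therefore a minimising sequence for $\JJ_\eps$. After translations, a subsequence converges to a minimiser $\bs A_*$, and along it
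\[
0\le\RR_{c_*}(z_n)=\EE(z_n)-c_*\II(z_n)-\VV_{c_*}(w_n)=\EE(z_n)-e_\mu+o(1).
\]
Hence $\EE(z_n)\to e_\mu$ and $\RR_{c_*}(z_n)\to0$, and \eqref{dR} gives $d(z_n,z_*)\to0$. This shows that $e_\mu$ is the infimum of $\EE$ over $S_\mu$. As the argument applies to every subsequence, it also proves (ii). If $z\in D_\mu$, the same inequalities show that $\Phi_\eps^{-1}w$ minimises $\JJ_\eps$ and that $\RR_{c_*}(z)=0$ for the corresponding $c_*$. So $D_\mu$ consists exactly of the states $z_*$, which proves (i).

In the strong case any two minimisers of $\JJ_\eps$ are within distance $\theta$ of each other after a translation. Proposition \ref{growth} shows that they coincide up to translation, which proves (iii). Finally, Theorem \ref{convergence} follows from the limits in Proposition \ref{minimisers}, because $\|w_2\|_1=O(\eps\mu^{1/2})$ and $\|(m(D)-1)w_{A_*}\|_1=O(\eps\mu^{1/2})$.
\end{proof}

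\begin{proof}[Proof of Theorem \ref{stability}]
(i) If the claim is false, there are families $z_n(\cdot)$ and times $t_n$ with $\dist(z_n(0),D_\mu)\to0$ and $\dist(z_n(t_n),D_\mu)\ge\delta_1$. By \eqref{continuity}, the conserved values of $\II$ and $\EE$ tend to $\mu$ and $e_\mu$. For large $n$, Lemma \ref{apriori} then shows that $\|w_n(t)\|_1\le M$ implies $\|w_n(t)\|_1\le M/2$, provided $\mu_0$ is small. By continuity in time, $\|w_n(t)\|_1\le M/2$ for all $t$. Theorem \ref{existence}(ii), applied to $z_n(t_n)$, gives a contradiction.

(ii) By (i) we may assume that $z=z(t)$ stays so close to $D_\mu$ that Proposition \ref{growth} applies. Translate $z$ and choose $\lambda$ as in that proposition, and let $c=c_0-\lambda\eps^2$. Then
\[
\FF_{c_*}(z)-\FF_{c_*}(z_*)=\RR_c(z)+\eps^2\mu\big(\cA_\eps(\bs A,\lambda)-\cA_\eps(\bs A_*,\lambda_*)\big)+(c-c_*)(\II(z)-\mu).
\]
Both $|c-c_*|$ and $\|w-w_*\|_1$ are bounded by $C\|\bs A-\bs A_*\|$. Proposition \ref{growth}, Young's inequality and \eqref{dR} therefore give
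\[
\dist(z,D_\mu)^2\le C_\mu\Big(|\FF_{c_*}(z)-\FF_{c_*}(z_*)|+|\II(z)-\mu|^2\Big).
\]
The right-hand side is independent of time. At $t=0$ it is bounded by a constant times $\dist(z(0),D_\mu)^2$, by \eqref{continuity}.
\end{proof}

\appendix
\section{Conservation laws}\label{app conservation}

By a classical solution we mean a solution of \eqref{euler}--\eqref{dynamic} with a regularly embedded surface for which $\bs v$, $p$, the elevation and their derivatives up to second order are continuous, bounded and square integrable, locally uniformly in time.

\begin{lemma}
The functionals $\EE$ and $\II$ are constant along classical solutions.
\end{lemma}

\begin{proof}
It suffices to show that $\FF_c$ is constant for each $c$. We work in the frame moving with speed $c$, where the velocity is $(-h,0)+\bs v$ with $h=h_c(y)$. The material derivative $D_t$ satisfies
\[
D_ty=v_2,\qquad D_tY=0,\qquad D_t\bs v=-(U'v_2,0)-\nabla p .
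\]
Write $P_1=\Psi_c(y)-\Psi_c(1)$, and introduce the one-forms
\[
\omega_1=v_2\,dx-v_1\,dy,\qquad\omega_2=h\big\{v_1v_2\,dx-\tfrac12(v_1^2-v_2^2)\,dy\big\}.
\]
The normal flux through $\Gamma$ is $\omega_1+h\,dy$. The material derivative of $H_c(q,\Psi_c(y))$ is
\[
hv_2(q-U')=h\big\{\partial_y(v_1v_2)+\tfrac12\partial_x(v_1^2-v_2^2)\big\}.
\]
The transport and divergence theorems now give
\begin{align*}
\frac{d}{dt}\KK&=\int_\Gamma p\,\omega_1+\int_\Gamma ph\,dy,\\
\frac{d}{dt}\int_\Omega\frac12|\bs v|^2&=-\int_\Omega U'v_1v_2-\int_\Gamma p\,\omega_1,\\
\frac{d}{dt}\int_\Omega H_c(q,\Psi_c(y))&=\int_\Omega U'v_1v_2+\int_\Gamma\omega_2,\\
\frac{d}{dt}\int_\Gamma R_c(y)\,dx&=-\int_\Gamma P_1U'\omega_1 .
\end{align*}
In the last line we have dropped the integral of the exact form $R_c'h\,dy$. On the material curve $\Gamma$ we have $D_t(\bs v\cdot d\bs x)=-U'\omega_1+d(\frac12|\bs v|^2-p)$. Integrating by parts, we obtain
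\[
\frac{d}{dt}\int_\Gamma P_1\,\bs v\cdot d\bs x=\int_\Gamma\omega_2+\int_\Gamma ph\,dy-\int_\Gamma P_1U'\omega_1 .
\]
This equals the sum of the previous four lines. Every integrand is at least quadratic in the disturbance, so there are no contributions from infinity.
\end{proof}

\section{The focussing condition}\label{app focussing}

\begin{lemma}
Suppose that Assumption \ref{concave} holds. Then Assumption \ref{focussing} holds
\begin{itemize}
\item[(i)] for all $\beta<\beta_0$ sufficiently close to $\beta_0$;
\item[(ii)] for all sufficiently small $\beta$, provided that $U'(1)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $\beta=\beta_0$ the function $\ell_{c_{\mathrm B}}$ is non-negative and vanishes only at $k=0$, while $\min\ell_c>0$ for $c<c_{\mathrm B}$. By continuity, $c_0$ exists for $\beta$ slightly below $\beta_0$, and $(c_0,k_0)\to(c_{\mathrm B},0)$ as $\beta\uparrow\beta_0$. Thus $\ell(0)\downarrow0$. By Lemma \ref{taylor}, the value of $\sigma_4$ in \eqref{gamma weak} stays bounded and $\sigma_3(k_0,-k_0,0)$ has a positive limit. Hence $\gamma\to-\infty$.

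(ii) Here $\max U=U(1)$. With $h_1=c-U(1)$ we have $h_1\le h_c\le h_1+C(1-y)$. Using the test function $\sinh ky/\sinh k$ for the upper bound, we find that
\[
h_1^2k\le n_c(k)\le h_1^2k\coth k+C(h_1+k^{-1}),\qquad k\ge1 .
\]
Since $n_c$ increases with $k$, it tends to zero locally uniformly as $h_1\to0$. So $c_0$ exists for every $\beta<\beta_0$. Now take $c=c_0$ and let $\beta\to0$. The inequality $\ell(\sqrt{g/\beta})\ge0$ gives $h_1^2\le2\sqrt{g\beta}$. The equation $\ell(k_0)=0$ then gives $k_0\to\infty$, $\beta k_0^2\to g$ and $h_1^2k_0\to2g$.

By \eqref{gamma weak}, $\frac14\gamma$ is the minimum over $(a_0,a_2)\in\R^2$ of the coefficient of $a^4$ in the value of $\VV_{c_0}$ per unit length at the periodic function
\[
w=a\cos k_0\xi+a^2(a_0+a_2\cos2k_0\xi).
\]
It suffices to make this coefficient negative for one choice, and we take $a_0=0$.

Change units so that the wavenumber and $g$ equal one. The depth is then $k_0$, and we let $t\in(0,k_0)$ be the distance from the top of the strip. In these units $\beta\to1$, $h\ge h_1\to\sqrt2$ and $h^{(n)}=O(k_0^{1/2-n})$ for $n\ge1$. Hence $G^{(n)}(\Psi_{c_0})=O(k_0^{-1/2})$ for $1\le n\le4$. The Taylor coefficients of $f$ and $j$ in $a$ are $O(e^{-t})$.

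Since $h''/h\ge0$, the maximum principle applies to each Fourier mode in the recursion for $\phi$. It shows that the coefficient of $a$ in $\phi$ is $O(k_0^{-1/2}te^{-t})$. The coefficients of $a^2$ and $a^3$ therefore have exponentially decaying right-hand sides, and they are $O(k_0^{-1/2})$. By minimality, $\phi$ enters $\partial_a\LL_{c_0}$ only through $\int\partial_aj\,(G(\Theta)-\frac12h^2)$. Its contribution up to order $a^4$ is thus $O(k_0^{-1})$.

By dominated convergence, the coefficient of $a^4$ tends to the corresponding coefficient in the mean value of
\[
\tfrac12w'^2+\tfrac12\eta^2\re Z'\big|_{t=0}-\int_0^\infty|Z'-1|^2\,dt,
\]
where, with $b_2=2a_2+\frac14$,
\[
Z'=1+ae^{-i\xi-t}+a^2b_2e^{-2i\xi-2t}+\cdots,\qquad\eta=a\cos\xi+\tfrac12a^2b_2\cos2\xi+\cdots .
\]
The omitted terms are higher harmonics, which do not contribute at order $a^4$. The limiting coefficient is $a_2^2-\frac3{16}b_2^2+\frac14b_2$. For $a_2=-\frac58$ it equals $-\frac3{64}$, so $\gamma<0$ for small $\beta$.
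\end{proof}

\end{document}
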